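# Non-round Einstein metrics on infinitely many even-dimensional spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $n\equiv2\pmod 4$, the sphere $S^n$ carries two non-isometric, non-round Einstein metrics of cohomogeneity one. Previously, the only even-dimensional spheres known to carry a non-round Einstein metric were $S^6,S^8,S^{10}$ and $S^{12}$. The result disproves a conjecture of Nienhaus and Wink. The proof perturbs an explicit approximate solution and uses no computer assistance.

## 1. Introduction

Which spheres admit an Einstein metric other than the round one? Every odd-dimensional sphere of dimension at least five does, by work of Jensen [J], Böhm [Bö], Boyer–Galicki–Kollár [BGK] and Ghigi–Kollár [GK].

In even dimensions, homogeneous Einstein metrics on spheres are round (Ziller [Z]). To my knowledge, the non-round examples found so far are the following.

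| Sphere | Non-round Einstein metrics |
|---|---|
| $S^6$, $S^8$ | infinitely many (Böhm [Bö]); further examples by Foscolo–Haskins [FH] and Chi [Chi] |
| $S^{10}$ | three (Nienhaus–Wink [NW]) |
| $S^{12}$ | two, by computer-assisted proofs (Buttsworth–Hodgkinson [BH], Wang [W2]) |

Nienhaus and Wink made the following conjecture, with which the numerical experiments of [W2] are consistent.

**Conjecture** [NW, Conjecture B]. *Only finitely many even-dimensional spheres admit non-round Einstein metrics of cohomogeneity one.*

They also raised the question of finiteness without any symmetry assumption. The following theorem settles both in the negative.

**Theorem.** *There is an $m_0$ such that, for every $m\ge m_0$, the sphere $S^{4m+6}\subset\mathbb H^{m+1}\oplus\operatorname{Im}\mathbb H$ carries two smooth metrics $g_+,g_-$ with $\operatorname{Ric}(g_\pm)=g_\pm$ that are invariant under the cohomogeneity one action*
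$$(\mathsf A,q)\cdot(\xi,v)=(\mathsf A\xi q^{-1},\,qvq^{-1}),\qquad (\mathsf A,q)\in Sp(m+1)\times Sp(1).$$
*They are not round and are not isometric to each other. The singular orbit $S^2=\{\xi=0\}$ is totally geodesic, and its Gauss curvature for $g_\pm$ tends to $(21\pm\sqrt{345})/8$ as $m\to\infty$. Both metrics descend to $\mathbb{RP}^{4m+6}$.*

I do not compute $m_0$, and the theorem does not cover dimensions divisible by four.

**Method.** We follow the strategy used by Wang [W1] for negative Einstein four-manifolds, which builds on [BH]. One writes the Einstein equation as a singular ODE, finds an approximate solution, bounds the inverse of the singular linear part, and applies Schauder's theorem. In [W1] the error is made small by high-precision numerics. Here it is small because the dimension is large, so one argument treats infinitely many dimensions.

Let $g_0$ be the unit round metric, and let $X_1,X_2,X_3$ generate the $Sp(1)$-action. Up to relative errors $O(1/m)$, the approximate solution has inverse metric
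$$\frac1{4m}\,g_0^{-1}+\frac{1}{2(1-c|v|^2)}\sum_jX_j\otimes X_j .$$
This is a Cheeger deformation [Che] of the round metric with a variable parameter. It is nondegenerate when $c<1$. A Lyapunov–Schmidt condition forces $3c^2+15c-10\to0$, and both roots of this quadratic are less than $1$.

The idea that the Einstein equation simplifies in large dimension appears in [Pe, §6] and [EST]. Our use of the Bianchi identity adapts a standard argument; see [EW].

## 2. The equations

### 2.1. Invariant metrics

Put $p=4m$, $\varepsilon=1/p$ and $n=p+6$. On $S^n$ put $x=|v|^2$ and $y=|\xi|^2=1-x$. We impose the additional symmetry $v\mapsto-v$, so our metrics are invariant under the antipodal map.

Let $\mathbf i_1,\mathbf i_2,\mathbf i_3$ be the standard imaginary quaternions, and define
$$U_j=(\xi\mathbf i_j,0),\qquad V_j=(0,[\mathbf i_j,v]),\qquad X_j=V_j-U_j .$$
For $0<x<1$, the orbit through $o_x=((\sqrt y,0,\dots,0),\sqrt x\,\mathbf i_3)$ is $S^{4m+3}\times S^2$. The isotropy group is $Sp(m)\times \mathrm{Pin}(2)$, and the tangent space of the orbit is
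$$\mathbb H^m\oplus\langle U_1,U_2\rangle\oplus\langle X_1,X_2\rangle\oplus\langle U_3\rangle .$$
The two planes are copies of the standard representation of $O(2)$, and the last summand is a nontrivial character.

An invariant metric on $\{0<x<1\}$ is therefore $g=dt^2+g_t$, where $g_t$ is given by five functions $Y,R,B,D>0$ and $w$. On $\mathbb H^m$ it is $Y$ times the metric of the unit sphere $S^{4m+3}$. On the remaining summands, for $j=1,2$,
$$|X_j|^2=B,\qquad |U_j+wX_j|^2=R,\qquad U_j+wX_j\perp X_j,\qquad |U_3|^2=D .$$
No nonzero vector tangent to the orbit is invariant, so $\operatorname{Ric}(\partial_t,\cdot)$ vanishes on the orbit directions.

The scalar curvature of $g_t$ is
$$S=\frac{p(p+8)}Y-\frac{p(2R+2w^2B+D)}{Y^2}+S_F,\tag{1}$$
$$S_F=\frac8B-\frac{2D}{B^2}+\frac8R-\frac{4w^2(B-D)^2}{RBD}-\frac{2D(1-w^2)^2}{R^2}.$$

To see this, note that the orbit fibres over $\mathbb{HP}^m$ with totally geodesic fibre $F=(Sp(1)\times Sp(1))/U(1)$. Formula (1) is O'Neill's formula, with integrability term $p\sum|U_j|^2/Y^2$.

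For $S_F$ use the standard formula $-\frac14\sum|[b_i,b_j]_{\mathfrak m}|^2-\frac12\sum\mathrm{Kill}(b_i,b_i)$, where $(b_i)$ is an orthonormal basis of a reductive complement $\mathfrak m$ [Be, Ch. 7]. Let $e_j,f_j$ be the standard generators of the two copies of $\mathfrak{sp}(1)$, whose values at $o_x$ are $U_j,X_j$. Take $\mathfrak m=\langle e_1,e_2,f_1,f_2,\frac12(e_3-f_3)\rangle$. Then
$$S_F=8\operatorname{tr}\mathcal G^{-1}+\frac2D-2D\operatorname{tr}(\mathcal G^{-1}\eta\mathcal G^{-1}\eta)-\frac1D\operatorname{tr}(\mathcal G^{-1}\eta\mathcal G\eta),$$
where $\mathcal G=\begin{pmatrix}R+w^2B&-wB\\-wB&B\end{pmatrix}$ and $\eta=\operatorname{diag}(1,-1)$. This expands to the stated expression.

For invariant variations, $\delta S=-\langle\operatorname{Ric}(g_t),\delta g_t\rangle$. Hence the diagonal Ricci curvatures of the orbit are
$$\rho_Y=-\tfrac1pY\partial_YS,\qquad \rho_R=-\tfrac12R\partial_RS,\qquad \rho_B=-\tfrac12B\partial_BS,\qquad \rho_D=-D\partial_DS .$$

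Let $L$ be the shape operator and $H=\operatorname{tr}L$. The tangential Ricci tensor of $g$ is $\operatorname{Ric}(g_t)-\nabla_tL-HL$, and $\operatorname{Ric}(\partial_t,\partial_t)=-\dot H-\operatorname{tr}L^2$ [EW]. In the frame $(U_j+wX_j)/\sqrt R,\ X_j/\sqrt B$, the off-diagonal entry of $L$ is $-\frac12\sqrt{B/R}\,\dot w$. This frame rotates with speed $\frac12\sqrt{B/R}\,\dot w$.

For functions of $t$, put $\mathcal L=\frac12\Delta$ and $\Gamma(f,h)=\frac12\dot f\dot h$, and let $K=(B/R)\Gamma(w,w)$. The tangential components of $\operatorname{Ric}-\Lambda g$ are then $E_Y,E_R,E_B,E_D$ and $\sqrt{B/R}\,E_w$, where
$$\begin{aligned}
E_Y&=\rho_Y-\Lambda-\mathcal L\log Y,& E_R&=\rho_R-\Lambda-K-\mathcal L\log R,\\
E_D&=\rho_D-\Lambda-\mathcal L\log D,& E_B&=\rho_B-\Lambda+K-\mathcal L\log B,
\end{aligned}\tag{2}$$
$$E_w=\mathcal Lw+\Gamma(\log(B/R),w)+\frac R{4B}\partial_wS .$$

### 2.2. New unknowns

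From now on a prime denotes $d/dx$. The unknowns are $u=(T,\zeta,\kappa,\varphi)$ and $P=1+y\psi$. Put
$$N=x+\kappa y,\quad r=\frac xN,\quad W=\frac{\kappa+x\varphi}N,\quad \beta=\frac1T-xT\zeta,\quad z=\frac1T+2xT\zeta,$$
and define the metric by
$$dt^2=\frac{dx^2}{4\varepsilon xyP},\quad Y=\frac y\varepsilon,\quad R=\frac{yr}\varepsilon,\quad w=yW,\quad B=\frac1\beta,\quad \frac1D=z+\frac{\varepsilon x}y.\tag{3}$$
Thus $\Gamma(f,h)=2\varepsilon xyPf'h'$. We always impose
$$\kappa(0)=\tfrac14P(0),\qquad \Lambda=1+\varepsilon\lambda,\qquad \lambda=8+3P(0)-6\varepsilon T(0).\tag{4}$$
The approximate solution is
$$u^c=\bigl(2(1-cx),\,0,\,\tfrac14,\,0\bigr),\qquad P=1 .$$

We use the abbreviations
$$a=3T\zeta,\qquad \sigma=\frac{\varepsilon D}y=\frac{\varepsilon}{yz+\varepsilon x},\qquad A=B(ya+\varepsilon),\qquad Q=Da+\sigma,$$
$$M=(1+w)(1-y\varphi),\qquad Z=NW^2(A+yQ).$$
They satisfy
$$\begin{gathered}z-\beta=xa,\qquad \frac BD-1=\frac{xA}y,\qquad 1-\frac DB=xQ,\qquad 1-w^2=rM,\\ D=\frac{1-x\sigma}z,\qquad \frac{\varepsilon(1-\sigma)}y=(z-\varepsilon)\sigma.\end{gathered}\tag{5}$$
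Differentiating (1) and substituting gives
$$\begin{aligned}
\rho_Y&=(1+8\varepsilon-4\varepsilon r-2\varepsilon\sigma)/y-4\varepsilon^2BW^2,\\
\rho_R&=r/y+4\varepsilon/(yr)-2\varepsilon xNW^2AQ-2\varepsilon\sigma M^2/y,\\
\rho_B&=2\beta+2x\beta Q+\varepsilon BW^2+2\varepsilon Z,\\
\rho_D&=2\beta^2D+\sigma/y-4\varepsilon Z+2\varepsilon\sigma M^2/y,\\
-\tfrac R{4B}\partial_wS&=rW+2x^2W(ya+\varepsilon)Q-2\varepsilon\beta WDM .
\end{aligned}\tag{6}$$
Also $K=2\varepsilon^2NPBw'^2$.

The equation $E_Y=0$ says that $\frac12\Delta x=\varepsilon b-x$, where
$$b=\lambda y-8+4r+2\sigma+4\varepsilon yBW^2-2xP.\tag{7}$$
**We now redefine $\mathcal L$ to be the operator**
$$\mathcal L f=2\varepsilon xyPf''+(\varepsilon b-x)f',$$
**and define the quantities (2) using this operator.** Then $E_Y=0$ identically. The operator $\mathcal L$ equals $\frac12\Delta$ exactly when
$$\mathcal R_5:=\frac{\frac12\Delta x-(\varepsilon b-x)}{xy}$$
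vanishes.

With $\Omega=Y^{p/2}RB\sqrt D$, we have $\frac12\Delta x=\varepsilon(xyP)'+2\varepsilon xyP\,\Omega'/\Omega$. Since $D'/D=-Dz'-\sigma/y$, this gives
$$\mathcal R_5=\varepsilon P'-\psi+\varepsilon P\Bigl(\frac{2B'}B-\frac{2N'}N-Dz'\Bigr)+\varepsilon\,\frac{3P(y-x)-xP\sigma-b}{xy}.\tag{8}$$
We normalise the other four equations as
$$\begin{aligned}\mathcal R_1&=-\frac{T^2}3\Bigl(2\beta E_B+\frac{E_D}D\Bigr),& \mathcal R_2&=\frac{E_D/D-\beta E_B}{3xT}-\frac\zeta T\mathcal R_1,\\ \mathcal R_3&=\frac NyE_R,& \mathcal R_4&=\frac N{xy}E_w-\frac{1-y\varphi}N\mathcal R_3 .\end{aligned}\tag{9}$$

A convenient test of the exact formulas here and in Section 4 is the round sphere of radius $\varepsilon^{-1/2}$. It has $P=\sigma=1$, $\kappa=\frac14$, $\varphi=0$, $B=(1+3x)/\varepsilon$, $z=\varepsilon$ and $\lambda=5$.

## 3. Linear estimates

Let $k\ge4$ be an integer, to be fixed in Section 5. **Constants $C$ are independent of both $k$ and $\varepsilon$. Constants $C_k$ may depend on $k$. We always assume that $\varepsilon$ is sufficiently small in terms of $k$.**

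For $f\in W^{k,\infty}_{\rm loc}([0,1))$ put
$$[f]_j=\operatorname{ess\,sup}\,y^{j+1/4}|f^{(j)}|,\qquad \|f\|=\max_{0\le j\le k}[f]_j,$$
and let $\mathcal Y=\{f:\|f\|<\infty\}$. The model operator is
$$J=2\varepsilon xy\,\partial_x^2-x\,\partial_x .$$

**Lemma 1.** *For $f\in\mathcal Y$, each of the following problems has a unique solution $\phi$ with $\phi'\in\mathcal Y$:*

1. *$J\phi-\nu\phi=f$, where $\nu=1$ or $\nu=3$;*
2. *$J\phi=f-f(0)$ with $\phi(0)=0$;*
3. *$J\phi+\phi=f+\mu x$ with $\phi'(0)=0$, where the constant $\mu$ is also unknown.*

*In each case*
$$\sup|\phi|+\max_{j<k}[\phi']_j+\|x\phi'\|+\|\varepsilon xy\phi''\|\le C_k\|f\|,\qquad [\varepsilon\phi']_k\le\frac Ck[f]_k.\tag{10}$$

The factor $1/k$ will allow us to treat first-order terms as perturbations.

*Proof.* Put $\nu=0$ in case 2 and $\nu=-1$ in case 3. Let $s=k-\frac34$ and $\Phi=[f]_k$. After $k$ differentiations, the equation for $h=\phi^{(k)}$ is
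$$2\varepsilon xyh''+\alpha h'-\gamma h=f^{(k)},\tag{11}$$
where $\alpha=2\varepsilon k(1-2x)-x$ and $\gamma=k+\nu+2\varepsilon k(k-1)\in[k-1,2k]$. Here $|f^{(k)}|\le\Phi y^{-s-1}$.

Applied to $y^{-s}$, the operator in (11) gives at most
$$(C_k\varepsilon-sx-\gamma y)\,y^{-s-1}\le-\tfrac k2\,y^{-s-1}.$$
Solve (11) with zero boundary values on an exhaustion of $(0,1)$. The maximum principle and a limiting argument give a solution with
$$|h|\le\frac{2\Phi}k\,y^{-s}.\tag{12}$$

Let $\chi=x^ky^{k+1/(2\varepsilon)}$, so that $2\varepsilon xy\chi'=\alpha\chi$. Then
$$(\chi h')'=\frac{\chi\,(f^{(k)}+\gamma h)}{2\varepsilon xy},\qquad |f^{(k)}+\gamma h|\le5\Phi y^{-s-1}.$$
The right side of the equation is integrable, so $\chi h'$ has limits at $0$ and $1$. Both limits vanish, since otherwise (12) would fail. We claim that
$$(\varepsilon k+x)|h'|\le C\Phi y^{-s-1}.\tag{13}$$

* For $x\le\varepsilon k/2$ we have $\alpha\ge\varepsilon k$, so $\chi/(2\varepsilon xy)\le\chi'/(\varepsilon k)$. Integration from $0$ gives $|h'|\le5\Phi y^{-s-1}/(\varepsilon k)$.
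* For $x\ge4\varepsilon k$, the function $\tilde\chi=\chi y^{-s-1}$ satisfies $2\varepsilon xy\tilde\chi'\le-\frac x2\tilde\chi$. Integration from $1$ gives $|h'|\le10\Phi y^{-s-1}/x$.
* On $[\varepsilon k/2,5\varepsilon k]$ we have $y^{-s-1}\le2$. There $|h|\le4\Phi/k$, and (11) gives $|h''|\le C|h'|/\varepsilon+C\Phi/(\varepsilon^2k)$. Every subinterval of length $\varepsilon$ contains a point where $|h'|\le8\Phi/(\varepsilon k)$. Grönwall's inequality gives $|h'|\le C\Phi/(\varepsilon k)$ on that subinterval.

This proves (13).

The solution of (11) is unique in the class $h=O(y^{-s})$, $h'=O(y^{-s-1})$. Indeed, for a homogeneous solution, integration by parts gives $\int_0^1\chi\bigl(h'^2+\gamma h^2/(2\varepsilon xy)\bigr)dx=0$.

It remains to choose the Taylor coefficients of $\phi$ at $0$ of order less than $k$. By (11), $J\phi-\nu\phi-f$ is a polynomial of degree less than $k$. Its $j$th derivative at $0$ is
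$$2\varepsilon j\,\phi^{(j+1)}(0)-\bigl(j+\nu+2\varepsilon j(j-1)\bigr)\phi^{(j)}(0)-f^{(j)}(0).$$
Set these equal to zero for $j=k-1,\dots,0$ in turn. The coefficient of $\phi^{(j)}(0)$ has modulus at least $1$, except when $(\nu,j)=(0,0)$ or $(-1,1)$, where it vanishes. In those cases we use the stated normalisation instead. The remaining discrepancy is $-f(0)$ in case 2. In case 3 it is $\mu x$, with $\mu=2\varepsilon\phi''(0)-f'(0)$.

All these Taylor coefficients are bounded by $C_k\|f\|$. The estimates (10) now follow from (12), (13) and integration. The bound on $\varepsilon xy\phi''$ follows from the equation itself. ∎

**Lemma 2.** *For $f\in\mathcal Y$, let*
$$\psi(x)=-\frac1\varepsilon\int_0^1\tau^{1/\varepsilon}f(1-\tau y)\,d\tau,\qquad P=1+y\psi.$$
*Then $\varepsilon P'-\psi=f$, $\|\psi\|\le\|f\|$ and $\|\varepsilon P'\|\le2\|f\|$.*

*Proof.* The equation is equivalent to $\partial_y(y^{1+1/\varepsilon}\psi)=-y^{1/\varepsilon}f/\varepsilon$, which the formula solves. Differentiating under the integral gives $[\psi]_j\le[f]_j/(1+3\varepsilon/4)$. Finally, $\varepsilon P'=\psi+f$. ∎

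## 4. The nonlinear estimate

Put $\delta=\varepsilon^{1/8}$ and
$$\mathfrak B=\{f\in\mathcal Y^5:\|f_i\|\le\delta\text{ for all }i\},\qquad I_+=[\tfrac12,\tfrac23],\qquad I_-=[-6,-5].$$
Given $(f,c)\in\mathfrak B\times I_\pm$, define $P$ from $f_5$ by Lemma 2. Then define $u$ and $\mu$ by Lemma 1 and the equations
$$\begin{aligned}
JT+T-2&=f_1+\mu x,\qquad T'(0)=-2c,\\
J\zeta-3\zeta&=f_2,\\
J\kappa&=f_3-f_3(0),\qquad\kappa(0)=P(0)/4,\\
J\varphi-\varphi&=f_4 .
\end{aligned}\tag{14}$$
Define $\lambda$ by (4).

The function $2(1-cx)$ solves $JT+T-2=0$. Hence each component $\phi$ of $u-u^c$ satisfies (10), with right sides $C_k\delta$ and $C\delta/k$. In particular, $u$ takes values in the box
$$\mathcal U=\{\tfrac12\le T\le15,\ |\zeta|\le10^{-3},\ \tfrac18\le\kappa\le\tfrac12,\ |\varphi|\le1\},$$
and $\frac12\le P\le2$. The functions $N,\beta,z$ are positive on $[0,1]\times\mathcal U$, so (3) defines a metric on $\{0<x<1\}$.

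### 4.1. Small terms

Call an expression $h$ **small** if $h\in\mathcal Y$ and, uniformly in $(f,c)$,
$$[h]_j\le C_k\delta^2\quad(j<k),\qquad [h]_k\le \frac{C\delta}k+C_k\delta^2 .$$
We write $h_1\equiv h_2$ if $h_1-h_2$ is small.

A **coefficient** is a fixed polynomial in $\varepsilon,\lambda,P,\sigma$ and the four quantities $xyu_i'$, over the ring of smooth functions of $(x,u)\in[0,1]\times\mathcal U$. Its **left value** is the value at $x=0$ of the resulting function of $x$. Its **right value** is obtained by formally substituting $x=P=\sigma=1$ and $xyu_i'=0$.

**Lemma 3.**

(a) *A coefficient times a small term is small.*

(b) *The terms $\varepsilon$, $\sigma$, $\zeta^2$, $\varepsilon\psi$, $\varepsilon u_i'$ and $\mathcal Lu_i-Ju_i$ are small. If $F,\tilde F$ are smooth functions of $(x,u)$, then $\varepsilon F'$ and $\Gamma(F,\tilde F)$ are small.*

(c) *If a coefficient $G$ has left value $0$, then $\varepsilon G/x$ is small.*

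(d) *If a coefficient $G$ has right value $0$, then $\varepsilon G/y$ is small. If both values vanish, then $\varepsilon G/(xy)$ is small.*

*Proof.* Let $|G|_*=\max_{j\le k}\operatorname{ess\,sup} y^j|G^{(j)}|$. Lemmas 1 and 2 give
$$|u-u^c|_*+|xy(u-u^c)'|_*+|P-1|_*\le C_k\delta .$$
We have $yz+\varepsilon x\ge(y+\varepsilon)/C$ and $y^j|(yz+\varepsilon x)^{(j)}|\le C_k(y+\varepsilon)$. Therefore
$$0<\sigma\le C,\qquad y^j|\sigma^{(j)}|\le\frac{C_k\varepsilon}{y+\varepsilon},\qquad\|\sigma\|\le C_k\varepsilon^{1/4}=C_k\delta^2 .$$
So every coefficient satisfies $\sup|G|\le C$ and $|G|_*\le C_k$.

(a) By the Leibniz rule, $[Gh]_j\le\sup|G|\,[h]_j+C_k\max_{i<j}[h]_i$.

(b) The first five terms are small by the estimates above and (10). For the others, use
$$\mathcal Lu_i-Ju_i=2(P-1)\,\varepsilon xyu_i''+b\,\varepsilon u_i',\qquad \Gamma(F,\tilde F)=2P\,(xyF')(\varepsilon\tilde F'),$$
together with $\|(P-1)\varepsilon xyu_i''\|\le C_k\delta^2$ and the chain rule.

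(c) Write $G=G_0+\sum_i xyu_i'G_i$, where the $G_i$ are coefficients and $G_0$ does not involve the $xyu_i'$. By (a) and (b), $\varepsilon G/x\equiv\varepsilon G_0/x$.

The term $\varepsilon\sigma'=\sigma^2(z-\varepsilon)-\sigma D\,\varepsilon z'$ is small, since $D$ is a coefficient by (5). Hence $h=\varepsilon G_0'$ is a small term plus a coefficient times $\varepsilon P'$. We have $[\varepsilon P']_k\le2\delta$. For $j<k$, the identity $P'=y\psi'-\psi$ gives $[\varepsilon P']_j\le C_k\varepsilon$. Thus
$$[h]_k\le C\delta+C_k\delta^2,\qquad [h]_j\le C_k\delta^2\quad(j<k).$$
Since $G_0(0)=0$, we have $\varepsilon G_0/x=\int_0^1h(\tau x)\,d\tau$. It follows that $[\varepsilon G_0/x]_j\le[h]_j/(j+1)$, which proves (c).

(d) By Hadamard's lemma, $G$ is a sum of coefficients multiplied by $y$, $P-1$, $1-\sigma$ or $xyu_i'$. On multiplication by $\varepsilon/y$, these four factors become $\varepsilon$, $\varepsilon\psi$, $(z-\varepsilon)\sigma$ and $\varepsilon xu_i'$. All are small. The last assertion follows from $1/(xy)=1/x+1/y$. ∎

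### 4.2. The Einstein equations modulo small terms

As a function of $(x,\kappa,\varphi)$, $w$ has partial derivatives
$$w_x=\frac{y\varphi-W}N,\qquad w_\kappa=\frac{xy(1-y\varphi)}{N^2},\qquad w_\varphi=\frac{xy}N.\tag{15}$$
So $w'$ is a coefficient. So are $xN'$, $D=(1-x\sigma)/z$, $A$, $Q$, $Z$ and $b$. We also have
$$1-r=\frac{y\kappa}N,\qquad M-1=\frac{y\kappa}N-y^2\varphi\Bigl(\frac\kappa N+W\Bigr).\tag{16}$$

By (4), the left values satisfy
$$\begin{gathered}N=\kappa,\quad P=4\kappa,\quad b=3P,\quad W=1,\quad D=B=1/z,\\ A=Q=B(a+\varepsilon),\quad M=2(1-\varphi),\quad w'=w_x=(\varphi-1)/\kappa.\end{gathered}\tag{L}$$
The right values satisfy
$$\begin{gathered}N=M=Q=1,\quad D=0,\quad A=\varepsilon B,\quad b=-4,\\ w'=w_x=-W,\quad (1-M^2)/y=-2\kappa.\end{gathered}\tag{R}$$

**Proposition 4.** *The following hold:*
$$\mathcal R_1\equiv JT+T-2,\quad \mathcal R_2\equiv J\zeta-3\zeta,\quad \mathcal R_3\equiv J\kappa,\quad \mathcal R_4\equiv J\varphi-\varphi,\quad \mathcal R_5\equiv\varepsilon P'-\psi .$$

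*Proof.* We use Lemma 3 throughout, along with the rules $\mathcal L(fh)=f\mathcal Lh+h\mathcal Lf+2\Gamma(f,h)$ and $\mathcal L\log f=\mathcal Lf/f-\Gamma(f,f)/f^2$.

**The term $\mathcal R_5$.** The last numerator in (8) has left value $3P-b=0$ and right value $-3-1+4=0$. The claim follows.

**The term $\mathcal R_3$.** Since $E_Y=0$, we have $E_R=\rho_R-\rho_Y-K-\mathcal L\log x+\mathcal L\log N$. Here
$$\mathcal L\log x=-1+\frac{\varepsilon(b-2yP)}x,\qquad \mathcal LN=(1-\kappa)(\varepsilon b-x)+y\mathcal L\kappa-4\varepsilon xyP\kappa',$$
$$\rho_R-\rho_Y=-\frac\kappa N+\frac{4\varepsilon\kappa^2y}{xN}-2\varepsilon xNW^2AQ+\frac{2\varepsilon\sigma(1-M^2)}y+4\varepsilon^2BW^2 .$$
Consequently
$$\mathcal R_3=\mathcal L\kappa-4xP\,\varepsilon\kappa'-\frac{2P}N(xN')(\varepsilon N')+\frac{\varepsilon G_R}{xy},$$
where $G_R$ is the coefficient
$$G_R=4\kappa^2y+2yNP-\kappa b+xN\Bigl[2\sigma\frac{1-M^2}y-2xNW^2AQ+4\varepsilon BW^2-2\varepsilon NPBw'^2\Bigr].$$
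Its left value is $\kappa(4\kappa+2P-b)=0$. Its right value is $4\kappa-4\kappa+(-2+4-2)\varepsilon BW^2=0$. Thus $\mathcal R_3\equiv\mathcal L\kappa\equiv J\kappa$.

**The term $\mathcal R_4$.** By (15), $-xw_x-rW=-xy\varphi/N$. The chain rule and (6) give
$$\begin{aligned}
\frac{N E_w}{xy}={}&\mathcal L\varphi-\varphi+\frac{1-y\varphi}N\mathcal L\kappa+2\varepsilon NP\Bigl[w_{xx}+2\sum_i w_{xu_i}u_i'+\sum_{i,j} w_{u_iu_j}u_i'u_j'\Bigr]\\
&+2\varepsilon NPw'\Bigl(\frac{B'}B+\frac{N'}N\Bigr)-2xNWaQ+\frac{\varepsilon NG_w}{xy},
\end{aligned}$$
where
$$G_w=bw_x+2(x-y)Pw'-2x^2WQ+2\beta WDM .$$
Each $w_{u_iu_j}$ is divisible by $xy$, so the term with the square bracket is small. The term $aQ=Da^2+a\sigma$ is also small.

The left value of $G_w$ is $P(\varphi-1)/\kappa+4(1-\varphi)=0$. Its right value is $4W-2W-2W=0$. Hence $\mathcal R_4\equiv J\varphi-\varphi$.

**The terms $\mathcal R_1$ and $\mathcal R_2$.** From (2) and (6),
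$$\beta E_B=\mathcal L\beta-\Lambda\beta+2\beta^2+2x\beta^2Q-B\Gamma(\beta,\beta)+\varepsilon G_B,\tag{17}$$
where $G_B=W^2+2\beta Z+2\varepsilon NPw'^2$. Substituting $1/D=z+\varepsilon x/y$ in $E_D$ gives
$$\begin{aligned}\frac{E_D}D={}&\mathcal Lz-\Lambda z+2\beta^2-D\Gamma(z,z)-4\varepsilon xP\sigma z'\\&+\varepsilon\Bigl[\frac{1-\Lambda x}y-4zZ-\frac{4\varepsilon xZ}y+\frac\varepsilon{y^2}\bigl(b+4xP-2xP\sigma+2M^2\bigr)\Bigr].\end{aligned}$$
By (7), the last round bracket equals
$$\lambda y+4\varepsilon yBW^2+(4r+2M^2-6)-2(1-xP)(1-\sigma).$$
Using $1-xP=y(1-x\psi)$ and (5), we obtain
$$\frac{E_D}D=\mathcal Lz-\Lambda z+2\beta^2-D\Gamma(z,z)-4\varepsilon xP\sigma z'+2\varepsilon x\psi(z-\varepsilon)\sigma+\varepsilon G_D,\tag{18}$$
where
$$G_D=1+\varepsilon\lambda-4zZ+4\varepsilon\frac{\varepsilon BW^2-xZ}y+\varepsilon\frac{4r+2M^2-6}{y^2}-2(z-\varepsilon)\sigma .$$
This is a coefficient. Indeed,
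$$\varepsilon BW^2-xZ=yW^2\bigl[\varepsilon B(1+x-\kappa x)-xN(Ba+Q)\bigr],$$
and $4r+2M^2-6=4(r+M-2)+2(M-1)^2$ is divisible by $y^2$ by (16).

By (5), $\beta^2Q\equiv\beta^2Da=\beta a(1-xQ)\equiv\beta a\equiv a/T$. Also $2\beta+z=3/T$ and $\beta+xa/3=1/T$. So (17) and (18) give
$$2\beta E_B+\frac{E_D}D\equiv3\mathcal L\frac1T-\frac3T+6\beta^2+4x\beta a\equiv-\frac3{T^2}(\mathcal LT+T-2).$$
This proves the claim for $\mathcal R_1$.

For $\mathcal R_2$, subtract the exact identity (17) from (18) and divide by $x$:
$$\begin{aligned}\frac{E_D/D-\beta E_B}x={}&\mathcal La-(1+\Lambda)a-2\beta^2Q+4\varepsilon yPa'-4\varepsilon P\sigma z'+2\varepsilon\psi(z-\varepsilon)\sigma\\&-\frac{D\Gamma(z,z)-B\Gamma(\beta,\beta)}x+\varepsilon\frac{G_D-G_B+ba}x .\end{aligned}$$
The quotient containing $\Gamma$ is small, because it equals
$$2P\bigl[D\cdot y(xa)'\cdot\varepsilon(z+\beta)'-BQ\cdot xy\beta'\cdot\varepsilon\beta'\bigr].$$
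By (4) and (L), the left values of $G_B$ and $G_D$ are
$$1+4\kappa(a+\varepsilon)+8\varepsilon(1-\varphi)^2\quad\text{and}\quad1-8\kappa(a+\varepsilon)+8\varepsilon(1-\varphi)^2+\varepsilon b .$$
Hence $G_D-G_B+ba$ has left value $(b-12\kappa)(a+\varepsilon)=0$. Therefore
$$\frac{E_D/D-\beta E_B}x\equiv\mathcal La-2a-\frac{2a}T\equiv3T(\mathcal L\zeta-3\zeta)+3\zeta(\mathcal LT+T-2).$$
This proves the claim for $\mathcal R_2$. ∎

## 5. Solving the equations

### 5.1. The fixed point

Let $F_i$ be the right side minus the left side of the $i$th congruence in Proposition 4. Define
$$\mathcal F(f,c)=\Bigl(F_1,\ F_2,\ F_3,\ F_4+F_3(0)\frac{1-y\varphi}N,\ F_5\Bigr).$$
Since $|F_3(0)|\le C_k\delta^2$, all five components are small. Their norms are thus at most $C\delta/k+C_k\delta^2$.

**Fix $k\ge\max(4,2C)$.** Then $\mathcal F(f,c)\in\mathfrak B$ for all sufficiently small $\varepsilon$. From now on constants may depend on this $k$.

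Let $\Pi_\pm$ be the nearest-point projection of $\mathbb R$ onto $I_\pm$. Consider the self-map
$$(f,c)\longmapsto\bigl(\mathcal F(f,c),\ \Pi_\pm(c\pm\mu)\bigr)\tag{19}$$
of $\mathfrak B\times I_\pm$. Give $\mathfrak B$ the topology of $C^{k-1}_{\rm loc}([0,1))$. It is convex, and it is compact by the Arzelà–Ascoli theorem.

The map (19) is continuous. To see this, take a convergent sequence of pairs $(f,c)$. The formula in Lemma 2, and the bounds and uniqueness in Lemma 1, show that $P$ and $u$ converge in $C^2_{\rm loc}([0,1))$ to the functions associated with the limit. Hence $\mu$ and $\lambda$ converge, and the $F_i$ converge pointwise on $(0,1)$. Since $\|F_i\|\le\delta$, they also converge in $C^{k-1}_{\rm loc}([0,1))$.

By the Schauder–Tychonoff theorem, (19) has a fixed point. At the fixed point, with $\tilde\mu=-f_3(0)$, equations (9) and (14) give
$$\mathcal R_1=\mu x,\qquad\mathcal R_2=0,\qquad E_R=\tilde\mu\,\frac yN,\qquad E_w=0,\qquad\mathcal R_5=0.\tag{20}$$
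In particular $\mathcal L=\frac12\Delta$, so the quantities (2) have their geometric meaning. It remains to show that $\mu=\tilde\mu=0$ and that the radial equation holds.

### 5.2. The first obstruction

**Lemma 5.** *At the fixed point, $\mu=-\frac43\varepsilon\bigl(3c^2+15c-10+O(\delta)\bigr)$.*

*Proof.* Let $\Theta=(B^2D)^{1/3}$ and $\bar E=\frac13(2E_B+E_D)$. By (9) and (20), both $E_B$ and $E_D$ equal $-\mu x/T(0)+O(x^2)$. Since $\Theta(0)=T(0)$, we get $(\Theta\bar E)'(0)=-\mu$.

On $[0,\frac12]$, the pair $(u,P)$ is $O(\delta)$-close to $(u^c,1)$ in $C^3$. By (2) and (6), on this interval
$$\begin{aligned}\Theta\bar E={}&\tfrac83(D/B)^{1/3}-\tfrac23(D/B)^{4/3}-\Lambda\Theta-\mathcal L\Theta+\frac{\Gamma(\Theta,\Theta)}\Theta\\&+\frac{\varepsilon\Theta}3\Bigl(2BW^2+\frac D{y^2}\Bigr)+O(\varepsilon^2),\end{aligned}$$
with the error measured in $C^1$. The first two terms together have derivative zero at $x=0$, because $D(0)=B(0)$. Using $b(0)=3P(0)$, we find that at $x=0$
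$$-\frac\mu\varepsilon=-(\lambda+b')\Theta'-5P\Theta''+\frac{2P\Theta'^2}\Theta+\Bigl[\frac\Theta3\Bigl(2BW^2+\frac D{y^2}\Bigr)\Bigr]'+O(\varepsilon).$$

Up to errors $O(\delta)$ in $C^2([0,\frac12])$, we have
$$B=D=\Theta=2(1-cx),\qquad P=1,\qquad W=\frac1{1+3x},\qquad r=\frac{4x}{1+3x}.$$
In particular, (7) gives $\lambda+b'(0)=16-2+O(\delta)$. Therefore
$$-\frac\mu\varepsilon=28c+4c^2+\Bigl(-8c-\frac{40}3\Bigr)+O(\delta)=\frac43(3c^2+15c-10)+O(\delta).\qquad∎$$

The polynomial $3c^2+15c-10$ is negative at $\frac12$ and $-5$, and positive at $\frac23$ and $-6$. If $c$ were an endpoint of $I_\pm$, Lemma 5 would show that $\pm\mu$ is nonzero and points into $I_\pm$. This contradicts $c=\Pi_\pm(c\pm\mu)$. So $c$ is an interior point, which forces
$$\mu=0,\qquad c=c_\pm+O(\delta),\qquad c_\pm=\frac{-15\pm\sqrt{345}}6.\tag{21}$$
Thus $E_Y=E_B=E_D=E_w=0$.

### 5.3. The second obstruction

**Lemma 6.** *We have $\tilde\mu=0$, and $\operatorname{Ric}g=\Lambda g$ on $\{0<x<1\}$.*

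*Proof.* Let $E_t=\operatorname{Ric}(\partial_t,\partial_t)-\Lambda$. The only tangential component of $\operatorname{Ric}-\Lambda g$ that may be nonzero is $E_R$, which has multiplicity two. The contracted Bianchi identity therefore reads
$$\dot E_t+HE_t-\frac{\dot R}RE_R=\tfrac12\dot E_t+\dot E_R .$$
Put $\mathcal C=E_t-2E_R$. Since $H=\dot\Omega/\Omega$, the identity becomes
$$(\Omega^2\mathcal C)'=-2RE_R\,(\Omega^2/R)'.\tag{22}$$

We also have $\mathcal C=H^2-\operatorname{tr}L^2-S+(n-2)\Lambda$. For fixed $\varepsilon$, formulas (1), (3) and (5), with $u'=O(y^{-1/4})$, give $\mathcal C=O(1/(xy))$ and $\Omega^2=O(x^2y^2)$. So $\Omega^2\mathcal C$ tends to zero at both ends.

Now $RE_R=\tilde\mu\,xy^2/(\varepsilon N^2)$. Integrating (22) over $(0,1)$ and integrating by parts gives
$$\tilde\mu\int_0^1xy^{p+1}\,\frac{B^2D}N\,\Bigl(\frac{xy^2}{N^2}\Bigr)'dx=0 .$$
Uniformly in $\varepsilon$, we have $y/C\le B^2D/N\le C$. Also $(xy^2/N^2)'\ge1-Cx$, because $\frac18\le N\le1$ and $N'$ is bounded. The integral is therefore at least
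$$C^{-1}\int_0^1xy^{p+2}dx-C\int_0^1x^2y^{p+1}dx .$$
These two integrals have orders $p^{-2}$ and $p^{-3}$, so the difference is positive for large $p$.

Hence $\tilde\mu=0$ and $E_R=0$. By (22), $\Omega^2\mathcal C$ is constant, and so it is zero. Thus $E_t=0$. ∎

## 6. Proof of the Theorem

### 6.1. Extension over the singular orbits

Write $X^2$ for $X\otimes X$. Let $\mathrm{Hor}$ be the inverse of the unit sphere metric on the summand $\mathbb H^m$, and let $\hat U=(\xi v,0)$. The tensors $\sum U_j^2$, $\sum V_j^2$, $\sum X_j^2$ and $\hat U^2$ are smooth and invariant on $S^n$. At $o_x$ we have $V_3=0$ and $\hat U=\sqrt x\,U_3$. The unit round metric has inverse
$$g_0^{-1}=4xy\,\partial_x^2+\frac1y\Bigl(\mathrm{Hor}+\sum U_j^2\Bigr)+\frac1{4x}\sum V_j^2 .$$

Using $(U_j+wX_j)^2=(1-w)U_j^2+wV_j^2-w(1-w)X_j^2$, we obtain from (3)
$$g^{-1}=\varepsilon g_0^{-1}+4\varepsilon xy^2\psi\,\partial_x^2+\varepsilon\Bigl(\frac{4\kappa-1}{4x}+\varphi\Bigr)\sum V_j^2-\varepsilon\varphi\sum U_j^2+\tilde\beta\sum X_j^2+\theta\,\hat U^2.\tag{23}$$
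Here
$$\tilde\beta=\beta-\varepsilon W(1-y\varphi),\qquad \theta=a+\varepsilon\,\frac{\varphi-1+W(1-y\varphi)}x .$$
Both are smooth functions of $(x,u)$, since the last numerator vanishes identically at $x=0$.

**Near $x=0$.** Let $v_j$ be the components of $v$, and let $\nabla$ be the round gradient. The tensor
$$\sum(\nabla v_j)^2=4xy^2\partial_x^2+\frac1{4x}\sum V_j^2$$
is smooth. The second and third terms of (23) add up to
$$\varepsilon\psi\sum(\nabla v_j)^2+\varepsilon\Bigl(\frac{4\kappa-1-\psi}{4x}+\varphi\Bigr)\sum V_j^2 .$$
The numerator vanishes at $x=0$ by (4). So $g^{-1}$ extends as a $C^2$ tensor. At $x=0$, its eigenvalues relative to $g_0^{-1}$ are $\varepsilon P(0)$, $\varepsilon$ and $\beta(0)$, which are positive.

**Near $y=0$.** We have $4xy^2\psi\,\partial_x^2=\psi(\nabla x)^2/(4x)$, and the smooth field $\nabla x$ vanishes on $\{\xi=0\}$. Moreover
$$u'=O(y^{-1/4}),\qquad u''=O(y^{-5/4}),\qquad\psi^{(j)}=O(y^{-j-1/4})\quad(j\le2).$$
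Since $y=|\xi|^2$, the tensor (23) extends with class $C^{1,1/2}$. Indeed, $u$ and $\psi(\nabla x)^2$ have first derivatives $O(|\xi|^{1/2})$ and second derivatives $O(|\xi|^{-1/2})$. At $y=0$, the eigenvalues of $g^{-1}$ relative to $g_0^{-1}$ are $\varepsilon$ normal to $S^2$ and $4\beta(1)$ tangent to $S^2$.

**Smoothness.** Thus $g$ is a $C^{1,1/2}$ metric on $S^n$ that is Einstein away from two submanifolds of codimension at least three. Its Christoffel symbols are continuous, so a cut-off argument shows that $\operatorname{Ric}g=\Lambda g$ holds weakly on all of $S^n$.

We now apply the regularity argument of DeTurck–Kazdan [DK]. Harmonic coordinates for $g$ are of class $C^{2,1/2}$. In them, $g$ is a $C^{1,1/2}$ weak solution of an elliptic system $g^{ab}\partial_a\partial_bg_{ij}=\mathcal Q_{ij}(g,\partial g)$ with $\mathcal Q$ smooth. So $g$ is smooth in these coordinates.

The group acts by isometries, and hence smoothly in the harmonic atlas. The identity map from the standard sphere to this smooth manifold is an equivariant $C^2$ diffeomorphism. An equivariant $C^1$ diffeomorphism between closed manifolds with smooth actions of a compact Lie group can be replaced by a smooth equivariant one [Pa]. Pulling back, we obtain a smooth invariant Einstein metric on the standard $S^n$.

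Let $g_\pm$ be $\Lambda$ times the metric obtained from $I_\pm$. Then $\operatorname{Ric}(g_\pm)=g_\pm$. Both metrics are invariant under the antipodal map, so they descend to $\mathbb{RP}^n$.

### 6.2. The metrics are non-round and distinct

The orbit $S^2=\{\xi=0\}$ is the fixed set of the isometry $-1\in Sp(m+1)$, so it is totally geodesic. By Section 6.1 and (21), its Gauss curvature for $g_\pm$ is
$$\frac{4\beta(1)}\Lambda=\frac2{1-c_\pm}+O(\delta)=\frac{21\pm\sqrt{345}}8+O(\delta).\tag{24}$$
A round metric with $\operatorname{Ric}=g$ has sectional curvature $1/(n-1)$, which tends to zero. So $g_\pm$ is not round for large $m$.

Homogeneous Einstein metrics on even-dimensional spheres are round [Z], so $g_\pm$ is not homogeneous. Each orbit of the identity component of its isometry group is a connected union of level sets of $x$. An orbit containing two level sets would be open, and then the group would be transitive. So the orbits are exactly the level sets, and $S^2$ is the only two-dimensional one.

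An isometry between $g_+$ and $g_-$ would therefore preserve this $S^2$. For large $m$, that contradicts (24). The Theorem is proved. ∎
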